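\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Cset{{\mathbb C}}
\def\Zset{{\mathbb Z}}
\def\Qset{{\mathbb Q}}
\def\Rset{{\mathbb R}}
\def\Tor{{\mathbb T}}
\def\A{{\boldsymbol{\mathsf A}}}
\def\U{{\boldsymbol{\mathsf U}}}
\def\B{{\widetilde{B}}}
\def\ex{{\mathbf{ex}}}
\def\inv{{\mathbf{inv}}}
\def\ninv{{\mathbf{ninv}}}
\def\VV{{\mathcal V}}
\def\TT{{\mathcal T}}
\def\RR{{\mathcal R}}
\def\NN{{\mathcal N}}
\def\OO{{\mathcal O}}
\def\la{\lambda}
\def\La{\Lambda}
\def\Om{\Omega}
\def\om{\omega}
\def\ep{\varepsilon}
\def\wt{\widetilde}
\def\mm{{\mathfrak m}}
\def\tf{{\mathfrak t}}
\def\reg{{\mathrm{reg}}}
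\def\sing{{\mathrm{sing}}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\MaxSpec}{MaxSpec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Supp}{Supp}
\begin{document}
\title{The symplectic leaves of cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the symplectic leaves of the Gekhtman--Shapiro--Vainshtein Poisson structure on the spectrum of every finitely generated upper cluster algebra, with any set of frozen variables inverted. In this generality only the open torus orbit of leaves had been described. The faces of the cone of Laurent exponents give finitely many families of Poisson subvarieties, each parametrized by a torus, and the leaves are the strata of the iterated singular loci of their members. It follows that all leaves are algebraic and that the Poisson Dixmier--Moeglin equivalence holds. We obtain a linear criterion for the number of torus orbits of leaves to be finite. Away from the zeros of the frozen variables this number is always finite, and the singularities are terminal. We apply the results to the irreducible representations of the root of unity quantizations.
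\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting}
The cluster algebras of Fomin and Zelevinsky \cite{FZ} are built from an exchange matrix $\B$ of size $N\times\ex$, where $\ex\subseteq[1,N]$ is the set of mutable indices, and from a partition
\[
[1,N]\setminus\ex=\inv\sqcup\ninv
\]
of the frozen indices into inverted and non-inverted ones. Suppose that $\B$ is compatible with a skew-symmetric integer matrix $\La$. Two structures then arise.
\begin{enumerate}
\item The upper cluster algebra $\U=\U(\B,\inv)$ carries the Gekhtman--Shapiro--Vainshtein (GSV) bracket $\{x_i,x_j\}=\la_{ij}x_ix_j$. It is invariant under a torus $T(\B)$ with cocharacter lattice $\Ker\B^\top$ \cite{GSV}.
\item For a primitive $\ell$-th root of unity $\ep^{1/2}$ there is an upper quantum cluster algebra $\U_\ep$. Under a mild condition on $\ell$ it contains $\U$ as a central subalgebra \cite{NTY,HLY}.
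\end{enumerate}
Assume that $\U$ is finitely generated and put $Y=\MaxSpec\U$. The method of De Concini--Procesi \cite{DP} and Brown--Gordon \cite{BG} organizes the irreducible representations of $\U_\ep$ along the symplectic leaves of $Y$. To use it, one has to know the leaves.

They are known for many varieties of Lie theory, see \cite{HL,KZ,Y,GY}. For a general cluster algebra much less is available. The leaves of a cluster torus were described in \cite{GSV}. Muller, Nguyen, Trampel and Yakimov \cite[Theorem A]{MNTY} proved that the smooth points of $Y$ at which no frozen variable vanishes form one $T(\B)$-orbit of leaves. They also observed that the number of such orbits can be infinite, because twisted conjugacy classes occur in Yakimov's classification \cite{Y} for Belavin--Drinfeld brackets. In this paper we find all the leaves of $Y$.

\subsection{Results on the classification of leaves}\label{1.2}
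The classification does not use exchange relations, and we state it in the following generality. Let $L=\Cset[x_1^{\pm1},\ldots,x_N^{\pm1}]$ be the coordinate ring of $\Tor=(\Cset^\times)^N$, with the bracket $\{x^m,x^{m'}\}=\La(m,m')x^{m+m'}$ of a skew-symmetric integer matrix $\La$.

\begin{definition}\label{dchart}
A \emph{Poisson algebra with a toric chart} is a finitely generated Poisson subalgebra $A\subseteq L$ that contains $x_1,\ldots,x_N$ and is stable under a subtorus $T\subseteq\Tor$ whose rational cocharacter space $\tf$ satisfies $\tf+\im\La=\Qset^N$.
\end{definition}

The algebra $\U$ is of this kind, with $T=T(\B)$. Put $Y=\MaxSpec A$. Let $\Sigma\subseteq\Rset^N$ be the cone spanned by the exponents of all Laurent monomials that occur in elements of $A$. It is spanned by the exponents of any generating set, so it is a rational polyhedral cone. For a face $F$ of $\Sigma$ define lattices and tori
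\begin{align*}
M_F&=\Zset^N\cap\Rset F, & O_F&=\MaxSpec\Cset[M_F],\\
K_F&=\{m\in M_F\mid\La(m,M_F)=0\}, & C_F&=\MaxSpec\Cset[K_F].
\end{align*}
Deleting the monomials with exponents outside $F$ is a homomorphism of Poisson algebras $\rho_F:A\to\Cset[M_F]$. Set
\[
W_F=\VV(\Ker\rho_F),\qquad W_F^\circ=W_F\setminus\bigcup_{F'\subsetneq F}W_{F'}.
\]
Call $F$ \emph{essential} if $W_F^\circ\neq\varnothing$. Since $W_\Sigma=Y$, the sets $W_F^\circ$ cover $Y$. Let $\wt W_F\subseteq W_F^\circ\times C_F$ be the part over $W_F^\circ$ of the closure of the image of $O_F\to Y\times C_F$. For $h\in C_F$ define the \emph{level set}
\[
Y_{F,h}=\{y\in W_F^\circ\mid(y,h)\in\wt W_F\},
\]
with its reduced structure. Finally, the \emph{smooth strata} of a variety $P$ are the connected components of $P^\reg$, $(P^\sing)^\reg$, $((P^\sing)^\sing)^\reg$, and so on.
\medskip

\noindent{\bf Theorem A.} {\em Let $A$ be a Poisson algebra with a toric chart, for instance a finitely generated upper cluster algebra with a GSV bracket. The symplectic leaves of $Y$ are exactly the smooth strata of the level sets $Y_{F,h}$, where $F$ is an essential face of $\Sigma$ and $h\in C_F$. Moreover, for each essential face $F$:
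\begin{enumerate}
\item[(i)] the projection $\wt W_F\to W_F^\circ$ is finite and surjective;
\item[(ii)] $\dim W_F=\dim F$, and the largest dimension of a leaf in $W_F$ is $\rk\La|_{M_F}$.
\end{enumerate}}
\medskip

The map $\wt W_F\to C_F$ is thus an analogue of the map that sends a matrix to its eigenvalues, whose fibers are finite unions of conjugacy classes. Theorem A implies that all leaves are locally closed and that $A$ satisfies the Poisson Dixmier--Moeglin equivalence. This equivalence fails for some finitely generated Poisson algebras \cite{BLLM}. Goodearl \cite{Go} proved it when there are finitely many torus invariant Poisson prime ideals, which need not be the case here. In fact, we show that $Y$ has finitely many $T$-orbits of leaves if and only if
\begin{equation}\label{crit}
K_F\cap\tf^\perp=0\quad\mbox{for every essential face }F.
\end{equation}

To prove Theorem A we realize $O_F$ as an open subset of a boundary stratum of a dlt model of $Y$, in the spirit of Koll\'ar's sources of log canonical centers \cite[Sect. 4.5]{Ko}. We then evaluate the identity relating a function to its Hamiltonian vector field at a zero of that field, supplied by Borel's fixed point theorem. The result is a logarithmic counterpart of Kaledin's theorem \cite{Ka} that a variety with symplectic singularities has finitely many leaves.

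\subsection{Results on the complement of the frozen divisor}
Return to $A=\U$, and put $x=\prod_{j\in\ninv}x_j$ and $Y^\circ=Y\setminus\VV(x)$. Our second result shows that infinite families of torus orbits of leaves occur only inside $\VV(x)$.
\medskip

\noindent{\bf Theorem B.} {\em Let $\U(\B,\inv)$ be a finitely generated upper cluster algebra such that $\B$ has a compatible skew-symmetric integer matrix.
\begin{enumerate}
\item[(i)] We have $W_\Sigma^\circ=Y^\circ$. The $T(\B)$-orbits of symplectic leaves of $Y^\circ$ are its smooth strata. In particular, there are finitely many.
\item[(ii)] The variety $Y$ has canonical Gorenstein singularities. The variety $Y^\circ$ has terminal singularities, and its singular locus has codimension at least $4$.
\end{enumerate}}
\medskip

The open stratum in (i) is the orbit found in \cite{MNTY}. Finiteness of the set of torus invariant Poisson primes of a cluster algebra was also considered in the preprint \cite{Zw}. Canonical singularities were obtained for locally acyclic cluster algebras in \cite{BMRS}. An argument of Keel \cite[Corollary 3.13]{CMMM} gives them for cluster varieties with enough global functions, meaning that every nontrivial monomial valuation is negative on some regular function. The main step here is that this condition holds automatically on $Y^\circ$.

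\subsection{Results on the quantum side}
The faces of $\Sigma$ also organize the representations of $\U_\ep$. Let $\TT_{\ep,F}$ be the subalgebra of the initial quantum torus spanned by the monomials with exponents in $M_F$. Write $2r_F=\rk\La|_{M_F}$. We denote by $\A\subseteq\U$ and $\A_\ep\subseteq\U_\ep$ the cluster algebra and its root of unity quantization.
\medskip

\noindent{\bf Theorem C.} {\em Let $\U_\ep$ be the root of unity upper quantum cluster algebra of a compatible pair $(\La,\B)$. Assume that it is finitely generated, and that $\ell$ is odd and coprime to the diagonal entries of the skew-symmetrizing matrix. Let $F$ be an essential face.
\begin{enumerate}
\item[(i)] Every irreducible representation of $\U_\ep$ over a point of $W_F$ factors through the image of a homomorphism $\U_\ep\to\TT_{\ep,F}$ and has dimension at most $\ell^{r_F}$.
\item[(ii)] Suppose that $\A=\U$ and that $\ell$ is coprime to a positive integer depending only on $(\La,\B,\inv)$. Then over a dense open subset of $W_F$ all irreducible representations are pulled back from $\TT_{\ep,F}$ and have dimension $\ell^{r_F}$.
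\item[(iii)] Suppose that $\A_\ep=\U_\ep$. Then the algebras $\U_\ep/\mm\U_\ep$, $\mm\in Y^\circ$, fall into finitely many isomorphism classes. If \eqref{crit} holds, the same is true for $\mm\in Y$. The complement in $Y^\circ$ of the fully Azumaya locus is a union of smooth strata of codimension at least $4$.
\end{enumerate}}
\medskip

By Theorem A, the dimension in (ii) is $\ell$ raised to half the dimension of the leaf. Theorem C is not a full classification of irreducible representations. We do not compute their dimensions over the smaller leaves of a level set, and we do not decide whether a singular point of $Y^\circ$ can be fully Azumaya.

\subsection{Organization of the paper and notation}
Section 2 collects background on Poisson varieties and birational geometry. Theorems A, B and C are proved in Sections 3, 4 and 5. Section 6 treats a special case and an example.

Varieties are complex and reduced. The standard basis of $\Zset^N$ is $e_1,\ldots,e_N$, and the dot product is $v\cdot m$. For a vector $v$, let $\partial_v$ be the vector field with $\partial_vx^m=(v\cdot m)x^m$, and let $\val_v$ be the \emph{monomial valuation}
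\[
\val_v\Big(\sum c_mx^m\Big)=\min\{v\cdot m\mid c_m\neq0\}.
\]
We write $H_f=\{f,-\}$, $\dlog x^m=\sum m_i\,dx_i/x_i$ for $m\in\Cset^N$, and
\[
\Om=\dlog x_1\wedge\cdots\wedge\dlog x_N.
\]
The analogous volume form on $O_F$ is $\Om_F$.

\section{Preliminaries on Poisson varieties and birational geometry}
This section states the known results that we use and derives the first properties of toric charts.

\subsection{Poisson varieties}\label{2.1}
By a \emph{Poisson subvariety} of an affine Poisson variety we mean a difference of zero loci of two Poisson ideals. It is a union of symplectic leaves. Its irreducible components and its singular locus are again Poisson subvarieties \cite{Po,BG}. Derivations of a finitely generated domain extend to its normalization \cite{Se}, and hence so do Poisson brackets.

\begin{lemma}\label{lstrata}
Suppose that every irreducible closed Poisson subvariety of a Poisson variety $P$ is symplectic at its general point. Then the leaves of $P$ are its smooth strata.
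\end{lemma}
\begin{proof}
A smooth stratum is a Poisson subvariety, so it is generically symplectic, say of dimension $2d$. The zero locus of the $d$-th exterior power of its Poisson bivector is empty or a divisor, and it is preserved by Hamiltonian flows. A component of it would be a Poisson subvariety of odd dimension, contrary to the assumption. So the stratum is symplectic and connected, hence a leaf.
\end{proof}

\subsection{Logarithmic forms}\label{2.2}
We use three facts.

(L1) For a prime divisor $E$ on a normal variety birational to $\Tor$, we have $\ord_E\Om\geq-1$, with equality if and only if $\ord_E$ is a monomial valuation. See \cite[Sect. 1]{GHK}.

(L2) Let $x_1,\ldots,x_N$ be nonzero rational functions on a normal variety $X$, and let $p:\Qset^N\to\Qset^N$ be skew-symmetric. For a prime divisor $E$ put $v_E=(\ord_Ex_i)_i$. Since $v_E\cdot p(v_E)=0$, we can define
\[
\tau_E=x^{p(v_E)}|_E\in\Cset(E)^\times\otimes\Qset.
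\]
This is the tame symbol along $E$ of the class $\sum_{i<j}(e_j\cdot p(e_i))\{x_i,x_j\}$ in rational Milnor $K_2$. The reciprocity law for tame symbols \cite[Proposition 1]{Kat} says that
\begin{equation}\label{recip}
\sum_E\dv_E(\tau_E)=0
\end{equation}
as a cycle of codimension two on $X$. The $2$-form attached to this class has at most a logarithmic pole along $E$, with residue $\dlog\tau_E$. For cluster varieties such classes were introduced by Fock and Goncharov \cite{FG}.

(L3) On a smooth projective variety, a holomorphic form of degree $k>0$ that is a $\Cset$-linear combination of forms $\dlog f_1\wedge\cdots\wedge\dlog f_k$ is zero. Indeed, on the open set where the $f_i$ are units, its class lies in $F^k\cap\overline{F^k}\cap W_k=0$, and logarithmic forms inject into cohomology \cite{De}.

A \emph{$\Qset$-unit} is an element of $\OO^\times\otimes\Qset$. On a normal variety $X$, an element of $\Cset(X)^\times\otimes\Qset$ is a $\Qset$-unit if and only if its divisor is zero.

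\subsection{Minimal models}
We follow the terminology of \cite{Ko}.

(M1) Let $(X,D)$ be a log canonical pair and $g:V\to X$ a projective log resolution. Let $\Delta$ be the sum of the strict transform of $D$ and the reduced exceptional divisor, so that $K_V+\Delta=g^*(K_X+D)+\Gamma$ with $\Gamma\geq0$ exceptional. A $(K_V+\Delta)$-minimal model program over $X$ with scaling contracts exactly the components of $\Gamma$. It ends with a $\Qset$-factorial dlt pair that is crepant over $(X,D)$ \cite[Theorem 3.4]{Bi}. The curves contracted at each step are negative on the transform of $\Gamma$. So the program is an isomorphism on $V\setminus\Supp\Gamma$.

(M2) Let $(X,\sum E_i)$ be a $\Qset$-factorial dlt pair. Then $X$ is klt. The \emph{strata}, that is, the irreducible components of intersections of the $E_i$, are normal, and the pair has simple normal crossings at their generic points. An intersection of strata is a union of strata \cite[Chapter 4]{Ko}.

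(M3) Let $(V,\Delta)$ be a dlt pair with rational coefficients, projective over a normal affine variety $X$. Suppose that it has a good minimal model over an open set $X^0$ whose preimage meets every stratum of $\lfloor\Delta\rfloor$. Then it has a good minimal model over $X$ \cite[Theorem 1.1]{HX}. In particular, its log canonical ring is a finitely generated $\Cset[X]$-algebra.

(M4) A differential form on the smooth locus of a klt variety extends to a regular form on every resolution \cite[Theorem 1.4]{GKKP}.

(M5) A normal variety with a reduced divisor has a projective log resolution to which every vector field tangent to the divisor lifts. The lift is tangent to the strict transform of the divisor \cite[Corollary 4.7]{GKK}.

\subsection{Poisson algebras with a toric chart}\label{2.4}
Let $A$ be as in Definition \ref{dchart}. Inverting $x_1,\ldots,x_N$ in $A$ gives $L$, so $\Tor$ is open in $Y$. Define $\la:\Qset^N\to\Qset^N$ by $\la(m)\cdot m'=\La(m,m')$. Then $H_{x^m}=x^m\partial_{\la(m)}$.

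Choose $\xi_1,\ldots,\xi_c\in\tf$ that project to a basis of $\Qset^N/\im\la$. Let $\mu_1,\ldots,\mu_c$ be the dual basis of $\Ker\la=(\im\la)^\perp$. Define a linear map $p:\Qset^N\to\Qset^N$ by
\begin{equation}\label{p}
p(\xi_j)=0,\qquad p(\la(m))=m-\sum_j(\xi_j\cdot m)\mu_j.
\end{equation}
It is skew-symmetric, because its image is orthogonal to the $\xi_j$ and $\la(m')\cdot p(\la(m))=\La(m',m)$. Let $\om$ be the invariant $2$-form on $\Tor$ with $\iota_{\partial_v}\om=\dlog x^{p(v)}$. It is the form attached to $p$ in (L2). Checking on monomials gives
\begin{equation}\label{ham}
df=\iota_{H_f}\om+\sum_j(\partial_{\xi_j}f)\dlog x^{\mu_j},\qquad f\in L.
\end{equation}

\begin{lemma}\label{lforms}
Let $Y^\nu$ be the normalization of $Y$.
\begin{enumerate}
\item[(i)] The divisor $D=-\dv\Om$ on $Y^\nu$ is effective and reduced, and $(Y^\nu,D)$ is log canonical.
\item[(ii)] If a prime divisor $E\subset Y^\nu$ is not in $D$, then $\ord_Ex^{\mu_j}=0$ for all $j$ and $\tau_E$ is constant.
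\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be the Poisson bivector and $2d=\rk\La$. The polyvector field $\Pi^d\wedge\partial_{\xi_1}\wedge\cdots\wedge\partial_{\xi_c}$ is regular on $(Y^\nu)^\reg$ and is a nonzero scalar multiple of $\Om^{-1}$. So $\Om$ has no zeros, and (i) follows from (L1).

In (ii), this polyvector field does not vanish at a general point of $E$. Near that point the tangent bundle is the direct sum of the image of $\Pi$ and the span of the $\partial_{\xi_j}$. The contractions of $\om$ and $\dlog x^{\mu_j}$ with Hamiltonian vector fields and with the $\partial_{\xi_i}$ are regular, since $\iota_{\partial_{\xi_i}}\om=0$, $\om(H_f,H_g)=\{g,f\}$ and $x^{\mu_j}$ is a Casimir. So these forms are regular along $E$, and their residues vanish.
\end{proof}

\section{Poisson side: the classification of symplectic leaves}
In this section we prove Theorem A and its consequences. Fix a Poisson algebra $A$ with a toric chart and an essential face $F$.

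\subsection{Statement of the main step}
Give $C_F$ the zero bracket. The map $O_F\to Y\times C_F$ is Poisson, so $\wt W_F$ and the level sets $Y_{F,h}$ are Poisson subvarieties.

\begin{theorem}\label{tkey}
The projection $\wt W_F\to W_F^\circ$ is finite and surjective. If $Z\subseteq\wt W_F$ is an irreducible closed Poisson subvariety, then at a general point of $Z$ the tangent space to the fiber of $Z\to C_F$ is spanned by the vector fields $H_f$, $f\in A$.
\end{theorem}

\subsection{A dlt model adapted to the face}\label{3.2}
The face of the dual cone $\Sigma^\vee$ that corresponds to $F$ spans $F^\perp$. So it contains a basis $v_1,\ldots,v_r$ of the lattice $\Zset^N\cap F^\perp$. Let $X\cong\Cset^r\times O_F$ be the toric variety of the cone spanned by this basis. Since $v_i\geq0$ on $\Sigma$, there is a birational morphism $X\to Y^\nu$. On the closed orbit $O_F$, the map to $Y$ is given by $\rho_F$.

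Compactify $X$ over $Y^\nu$ and resolve, to get a projective log resolution $V\to Y^\nu$ that contains $X$ as an open subset. In the notation of (M1), $\Gamma=\dv\Om+\Delta$ is disjoint from $X$. We obtain a $\Qset$-factorial dlt pair $(Y',D')$ and a projective birational morphism $\pi:Y'\to Y$ such that
\begin{itemize}
\item $X$ is open in $Y'$, and $D'=-\dv\Om$;
\item every prime divisor of $Y'$ outside $D'$ is a divisor of $Y^\nu$.
\end{itemize}
For $f=\sum c_mx^m\in A$ we have $H_f=\sum c_mx^m\partial_{\la(m)}$. The valuation of a component of $D'$ is monomial by (L1), and it is nonnegative on the monomials of $f$. Hence $H_f$ is regular on $Y'$ and tangent to $D'$ and to its strata.

Let $E_i\subseteq D'$ be the divisor of $v_i$, and let $S$ be the closure of $O_F$ in $Y'$. Then $S$ is a component of $E_1\cap\cdots\cap E_r$ (with $S=Y'$ if $r=0$), and $\pi(S)=W_F$. Put $S_0=S\cap\pi^{-1}(W_F^\circ)$.

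\begin{lemma}\label{lpoles}
Let $E$ be a prime divisor on a normal birational model of $O_F$ that maps to $W_F$. If $\Om_F$ has a pole along $E$, then the image of $E$ does not meet $W_F^\circ$. The only components of $D'$ that meet $S_0$ are $E_1,\ldots,E_r$.
\end{lemma}
\begin{proof}
By (L1), $\ord_E=\val_u$ for a nonzero linear form $u$ on $M_F$. This valuation is nonnegative on $\rho_F(A)$, and the exponents of $\rho_F(A)$ span the cone $F$. So $F'=F\cap u^\perp$ is a proper face of $F$, and the center of $\ord_E$ is $W_{F'}$. This proves the first claim.

If another component of $D'$ meets $S$, then by (M2) each component of the intersection is a divisor of $S$ at whose generic point $D'$ has normal crossings. The iterated residue $\pm\Om_F$ of $\Om$ has a pole along this divisor, and the first claim applies.
\end{proof}

\subsection{The local form of $\om$}\label{3.3}
Fix $s\in S_0$, and work on a sufficiently small Zariski neighborhood of $s$ in $Y'$. There $D'=E_1+\cdots+E_r$. By $\Qset$-factoriality there are $u_i\in\Cset(Y)^\times\otimes\Qset$ with $\dv u_i=E_i$. For $m\in\Qset^N$ put
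\[
[m]=x^m\prod_iu_i^{-v_i\cdot m},\qquad\eta_i=\dlog u_i,\qquad q_{il}=v_l\cdot p(v_i).
\]
On $X$ the divisor of $x^m$ is $\sum(v_i\cdot m)E_i$. So $[m]$ is a $\Qset$-unit at the generic point of $S$.

\begin{lemma}\label{llocal}
The following hold near $s$.
\begin{enumerate}
\item[(i)] Each $[\mu_j]$ is a $\Qset$-unit.
\item[(ii)] There are $\Qset$-units $z_i$ with $z_i|_{E_i}=[p(v_i)]|_{E_i}$.
\item[(iii)] The form
\[
\om_0=\om-\sum_i\eta_i\wedge\dlog z_i-\sum_{i<l}q_{il}\,\eta_i\wedge\eta_l
\]
is regular on every resolution.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{lforms}(ii).

(ii) By the same lemma, only the components of $D'$ contribute to \eqref{recip} on $Y'$. So the divisor of $\tau_{E_i}=x^{p(v_i)}|_{E_i}$ is supported on the intersections $E_i\cap E_l$, $l\neq i$. The same is then true for $[p(v_i)]|_{E_i}$. Let $Q$ be a component of $E_i\cap E_l$ through $s$. By (M2), $Q\cap S$ is a union of strata. A stratum properly contained in $S$ lies in a further component of $D'$, so it misses $s$ by Lemma \ref{lpoles}. Hence $Q\supseteq S$, and $[p(v_i)]$ is a $\Qset$-unit at the generic point of $Q$. Thus $[p(v_i)]|_{E_i}$ has zero divisor near $s$. As $E_i$ is normal, it is a $\Qset$-unit, and it lifts to a $\Qset$-unit on $Y'$ near $s$.

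(iii) By Lemma \ref{lforms}(ii), $\om_0$ has no poles outside $D'$. Along $E_i$ it has at most a logarithmic pole, with residue
\[
\Big(\dlog x^{p(v_i)}-\dlog z_i-\sum_lq_{il}\eta_l\Big)\Big|_{E_i}=0.
\]
So $\om_0$ is regular in codimension one, and (M4) applies.
\end{proof}

Let $m\in K_F$. Then $\la(m)\in F^\perp$, say $\la(m)=\sum c_iv_i$. Put $a_j=\xi_j\cdot m$. By \eqref{p}, $m=\sum c_ip(v_i)+\sum a_j\mu_j$. Since $x^m=[m]$, we get
\begin{equation}\label{casimir}
x^m|_S=\prod_iz_i^{c_i}\prod_j[\mu_j]^{a_j}\Big|_S\quad\mbox{in }\Cset(S)^\times\otimes\Qset.
\end{equation}
So $x^m$ is a unit on the normal variety $S_0$. Therefore $O_F\to C_F$ induces a morphism $\chi:S_0\to C_F$. The map $S_0\to W_F^\circ$ is proper and surjective. Hence the image of $(\pi,\chi):S_0\to W_F^\circ\times C_F$ is closed, and it equals $\wt W_F$. This image is proper and affine over $W_F^\circ$, so it is finite over it. This proves the first assertion of Theorem \ref{tkey}.

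\subsection{Zeros of vector fields}
\begin{lemma}\label{lzero}
Let $V'\to Y$ be a projective birational morphism with $V'$ smooth, and let $G\subset V'$ be a smooth prime divisor. For a general point $y$ of the image of $G$ the following holds. Any vector field on $V'$ that is tangent to $G$ and to the fiber $G_y$ has a zero on each component of $G_y$.
\end{lemma}
\begin{proof}
Let $\NN$ be the conormal bundle of $G$. An element $a\in A$ with $\ord_Ga=n$ defines a section of $\NN^n$. Every nonzero rational function on $G$ is the restriction of a quotient $a/b$, with $a,b\in A$ of equal order along $G$. So the sections of some $\NN^n$ define a birational map of $G$ onto its image. For general $y$, each component $P$ of $G_y$ is smooth and projective, and the same holds for $\NN^n|_P$.

The vector field acts on $\NN|_P$. Its flow on $P$ therefore lies in the stabilizer of the class of $\NN|_P$ in $\mathrm{Aut}^0(P)$. This algebraic group acts faithfully on the linear system of $\NN^n|_P$, so it is linear. The closure of the flow is a connected commutative subgroup. It has a fixed point on $P$ by Borel's theorem.
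\end{proof}

\subsection{Proof of Theorem \ref{tkey}}
The fields $H_f$ are tangent to the fibers of $Z\to C_F$. We show that they span the tangent spaces of these fibers. Let $Z'\subseteq S$ be the closure of the preimage of $Z$ in $S_0$. If $Z'=Y'$, then $F=\Sigma$ and the claim is clear on $\Tor$. Assume that $Z'\neq Y'$.

The fields $H_f$ preserve the ideal of $Z'$. So they lift to its normalized blow-up and are tangent to the preimage of $Z'$. Applying (M5), we obtain a resolution $V'\to Y'$ to which all $H_f$ lift, and a smooth prime divisor $G\subset V'$ to which they are tangent, such that $G$ maps into $Z'$ and dominates $Z$.

Let $z=(y,h)\in Z$ be general. Then $Z$ is smooth at $z$, the map $G\to Z$ is smooth along its nonempty fiber $G_z$, and $Z\to Y$ is an immersion at $z$ because $Z$ is finite over its image. Also $G_z$ is a union of components of $G_y$. In the Zariski cotangent space of $Y$ at $y$, the annihilator of the Hamiltonian vectors consists of the differentials of those $f\in A$ for which $H_f(y)=0$. So it suffices to prove:
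\begin{equation}\label{goal}
\mbox{if }H_f(y)=0,\mbox{ then }df=\dlog x^m\mbox{ on }T_zZ\mbox{ for some }m\in K_F\otimes\Cset.
\end{equation}
Here $\dlog x^m$ is pulled back from $C_F$.

Write $H=H_f$. It is tangent to $G_y$, so by Lemma \ref{lzero} it vanishes at a point $o\in G_z$. Let $s\in S_0$ be the image of $o$, and use the notation of Sect. \ref{3.3}. Substituting Lemma \ref{llocal}(iii) into \eqref{ham} gives
\begin{equation}\label{expand}
df=\iota_H\om_0+\sum_i\eta_i(H)\dlog z_i+\sum_j(\partial_{\xi_j}f)\dlog[\mu_j]+\sum_ig_i\eta_i,
\end{equation}
where
\[
g_i=-H(\log z_i)+\sum_lq_{li}\,\eta_l(H)+\sum_j(v_i\cdot\mu_j)\,\partial_{\xi_j}f.
\]
The functions $\eta_i(H)$ are regular near $s$, because $H$ is tangent to $E_i$. Also $\partial_{\xi_j}f\in A$. So the $g_i$ are regular near $s$. Taking the residue of \eqref{expand} along $E_i$ shows that $g_i$ vanishes on $E_i$.

Put
\[
c_i=\eta_i(H)(s),\quad a_j=(\partial_{\xi_j}f)(y),\quad n=\sum c_iv_i,\quad m=p(n)+\sum a_j\mu_j.
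\]
Since $H(o)=0$, the function $H(\log u)$ vanishes at $s$ for every $\Qset$-unit $u$. The equation $g_i(s)=0$ therefore reads $v_i\cdot m=0$. So $m\in M_F\otimes\Cset$. Evaluating
\[
0=H(\log x^{\mu_j})=H(\log[\mu_j])+\sum_i(v_i\cdot\mu_j)\eta_i(H)
\]
at $s$ gives $n\cdot\mu_j=0$. Thus $n$ lies in the complex span of $\im\la$, and \eqref{p} gives $\la(m)=n$ and $\xi_j\cdot m=a_j$. As $n$ is orthogonal to $F$, we conclude that $m\in K_F\otimes\Cset$.

Now restrict \eqref{expand} to $G$ near $o$. The function $g_i$ vanishes on $G$, and $\eta_i$ has at most a logarithmic pole along $G$. So $g_i\eta_i$ restricts to zero. The form $\om_0$ is regular on $V'$, so $\iota_H\om_0$ vanishes at $o$. Hence on $T_oG$ we have
\[
df=\sum_ic_i\dlog z_i+\sum_ja_j\dlog[\mu_j].
\]
By \eqref{casimir}, differentiated and extended linearly to $K_F\otimes\Cset$, the right side is the pullback of $\dlog x^m$ from $C_F$. Since $T_oG\to T_zZ$ is surjective, \eqref{goal} follows.\qed

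\subsection{Proof of Theorem A}
Part (i) is contained in Theorem \ref{tkey}, and it shows that the level sets cover $Y$. Let $Z$ be an irreducible closed Poisson subvariety of $Y_{F,h}$. By Theorem \ref{tkey} for $Z\times\{h\}$, it is generically symplectic. By Lemma \ref{lstrata}, the leaves in $Y_{F,h}$ are its smooth strata.

It remains to prove (ii). The fibers of $O_F\to C_F$ are symplectic of dimension $2r_F=\rk\La|_{M_F}$. Their symplectic forms are the restrictions of an invariant $2$-form $\varpi$ on $O_F$. By Theorem \ref{tkey} for $Z=\wt W_F$, the fibers of $\wt W_F\to C_F$ are symplectic at a general point of $\wt W_F$. So the dominant map $\phi:O_F\dashrightarrow\wt W_F$ is generically a family of Poisson submersions between symplectic manifolds. The fibers of such a submersion are symplectic. Let $2e$ be their dimension. On the symplectic complement of a fiber, $\varpi$ agrees with the pullback of the symplectic form of the target. Since $\Om_F$ is the product of $\varpi^{r_F}$ with a volume form of $C_F$, it follows that
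\[
\Om_F=\varpi^e\wedge\phi^*\beta
\]
for a rational volume form $\beta$ on $\wt W_F$.

By Lemma \ref{lpoles}, $\Om_F$ has no poles on a resolution of $S_0$. So $\varpi^e$ restricts to a nonzero holomorphic form on a general fiber of this resolution over $\wt W_F$. That fiber is smooth and projective, so $e=0$ by (L3). Hence $\dim W_F=\dim F$, and the Poisson structure has rank $2r_F$ at a general point of $W_F$. By semicontinuity this is its largest rank on $W_F$.\qed

\subsection{Consequences}
\begin{corollary}\label{cmain}
Let $A$ be a Poisson algebra with a toric chart.
\begin{enumerate}
\item[(i)] Every symplectic leaf of $Y$ is Zariski locally closed.
\item[(ii)] For a Poisson prime ideal $P$ the following are equivalent: $P$ is locally closed in the Poisson prime spectrum; $P$ is the largest Poisson ideal in some maximal ideal; the only Casimirs in the fraction field of $A/P$ are the constants.
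\item[(iii)] There are finitely many $T$-orbits of leaves if and only if \eqref{crit} holds.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) is immediate from Theorem A.

(ii) Each condition implies the next one for every finitely generated Poisson algebra \cite{Oh}. Assume the last. Choose $F$ so that $W_F^\circ$ contains the generic point of $Z=\VV(P)$. Choose a component of the preimage of $Z$ in $\wt W_F$ that dominates $Z$. On it, each $x^m$ with $m\in K_F$ is a Casimir and is algebraic over $\Cset(Z)$. The coefficients of its minimal polynomial are Casimirs, hence constants. So $x^m$ is constant, and $Z\cap W_F^\circ$ lies in one level set. By Theorem A, $Z$ has a Zariski open leaf. Every Poisson prime that strictly contains $P$ contains the ideal of the complement of this leaf in $Z$. So $P$ is locally closed.

(iii) The map $\wt W_F\to C_F$ is dominant and $T$-equivariant, and $T$ is transitive on $C_F$ exactly when $K_F\cap\tf^\perp=0$. In that case $W_F^\circ=T\cdot Y_{F,1}$ contains finitely many $T$-orbits of leaves. Conversely, each leaf in $W_F^\circ$ meets only finitely many level sets $Y_{F,h}$, since these are unions of leaves and $\wt W_F\to W_F^\circ$ is finite. If there are finitely many $T$-orbits of leaves, then finitely many $T$-orbits have dense union in $C_F$. These orbits are closed, so the action is transitive.
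\end{proof}

\section{Poisson side: the complement of the frozen divisor}
In this section we prove Theorem B. Let $\U=\U(\B,\inv)$ be as in that theorem, and put $\U^\circ=\U[x^{-1}]=\Cset[Y^\circ]$.

\subsection{The toric chart of a seed}\label{4.1}
Let $b^k$, $k\in\ex$, be the columns of $\B$. Compatibility means that
\[
\la(b^k)=d_ke_k,\qquad k\in\ex,
\]
for positive integers $d_k$. In particular the $b^k$ are linearly independent. The map $\B^\top\La$ is onto $\Qset^\ex$, so $\tf=\Ker\B^\top$ satisfies $\tf+\im\La=\Qset^N$. Thus $\U$ and $\U^\circ$ are Poisson algebras with a toric chart. They are normal, being intersections of normal domains. From \eqref{p} we get
\begin{equation}\label{pk}
p(e_k)=b^k/d_k,\qquad k\in\ex.
\end{equation}

The union of $\Tor$ and the tori of the adjacent seeds is open in $Y^\circ$, with complement of codimension at least two \cite[Proposition 4.6]{MNTY}. On each of these tori, $\Om$ is an invariant volume form. On the $k$-th one, the $x_i$ with $i\neq k$ are units, and $x_k$ is a unit times $1+x^{b^k}$. Hence $\dv\Om=0$ on $Y^\circ$, and the divisors of the $x_k$ on $Y^\circ$ are reduced and have no common components.

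For $j\in\ninv$ the element $x_j$ is prime in $\U$ \cite[Proposition 4.3]{MNTY}, and the valuation of its divisor is $\val_{e_j}$. Therefore
\begin{equation}\label{KY}
\dv(x\Om)=0\quad\mbox{on }Y.
\end{equation}

\subsection{Degeneration to the cluster torus}
Choose $w\in\Zset^N$ with $w\cdot b^k>0$ for all $k\in\ex$. Put $y_i=t^{-w_i}x_i$, and consider the Rees algebra of $\val_w$,
\[
\RR=\bigoplus_{n\in\Zset}\{f\in\U^\circ\mid\val_wf\geq n\}\,t^{-n}=\U^\circ[t^{\pm1}]\cap\Cset[y_1^{\pm1},\ldots,y_N^{\pm1},t].
\]
It is normal, and $\RR/t\RR$ embeds in $\Cset[y_1^{\pm1},\ldots,y_N^{\pm1}]$. This is a one-parameter version of the degeneration by principal coefficients in \cite{GHKK}. The next proof uses (M3) in the way that Odaka and Xu \cite{OX} use it to construct log canonical models.

\begin{lemma}\label{lrees}
The algebra $\RR$ is finitely generated.
\end{lemma}
\begin{proof}
Take the subalgebra generated by $t$, all $y_i$, the inverses of the frozen $y_j$, and the elements $t^{-\val_wf}f$ for $f$ in a finite generating set of $\U^\circ$. Let $\RR_0\subseteq\RR$ be its normalization and $X_0=\MaxSpec\RR_0$. The open subset $t\neq0$ of $X_0$ is $Y^\circ\times\Cset^\times$. The open subset $y_1\cdots y_N\neq0$ is $\Tor\times\Cset$.

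Choose a projective resolution $V\to X_0$, an isomorphism over $\Tor\times\Cset$, on which the complement of $\Tor\times\Cset^\times$ has simple normal crossings. Let $E_0\subset V$ be the closure of $\Tor\times\{0\}$. Call a prime divisor \emph{vertical} if $t$ vanishes on it. Define
\[
\Delta=\sum_{E\text{ exceptional, not vertical}}E\;+\;\frac12\sum_{E\text{ vertical},\ E\neq E_0}E.
\]
The pair $(V,\Delta)$ is dlt, and every stratum of $\lfloor\Delta\rfloor$ meets the locus $t\neq0$. The variety $Y^\circ\times\Cset^\times$ is log canonical by (L1). So $(V,\Delta)$ has a good minimal model over it, by (M1). By (M3), the algebra
\[
\bigoplus_{n\geq0}H^0(V,2n\Gamma),\qquad\Gamma=\dv(dt\wedge\Om)+\Delta,
\]
is finitely generated.

By (L1), $\ord_E(dt\wedge\Om)\geq\ord_Et-1$ for every $E$. This order is zero for $E_0$ and for the divisors of $Y^\circ\times\Cset^\times$. Hence $\Gamma$ is effective, it contains every vertical divisor other than $E_0$, and its remaining components are exceptional. Therefore $\bigcup_nH^0(V,2n\Gamma)$ consists of the functions that are regular on $Y^\circ\times\Cset^\times$ and along $E_0$. This union is $\RR$. So $\RR$ is a quotient of a finitely generated algebra.
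\end{proof}

\begin{proposition}\label{pcone}
The exponents of the elements of $\U^\circ$ span $\Rset^N$ as a cone.
\end{proposition}
\begin{proof}
Apply \eqref{recip} to the normal variety $\MaxSpec\RR$. By Lemma \ref{lforms}(ii), $\tau_E$ is constant for every divisor $E$ that meets $Y^\circ\times\Cset^\times$. The only other prime divisor is $Y_0=\MaxSpec\RR/t\RR$. There $v_{Y_0}=w$ and $\tau_{Y_0}=y^{p(w)}$. So $y^{p(w)}$ has zero divisor on $Y_0$.

The frozen $y_j$ are units. For $k\in\ex$, equation \eqref{pk} gives
\[
e_k\cdot p(w)=-w\cdot p(e_k)=-w\cdot b^k/d_k<0.
\]
So a combination, with positive coefficients, of the divisors of the $y_k$, $k\in\ex$, is zero on $Y_0$. These functions are regular, so their divisors are effective, and each of them must be zero. By Krull's principal ideal theorem every $y_k$ is a unit of $\RR/t\RR$. Hence the monomial $x_k^{-1}$ occurs in some element of $\U^\circ$. So the cone contains $\pm e_i$ for all $i$.
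\end{proof}

\begin{corollary}\label{ccan}
We have $W_\Sigma^\circ=Y^\circ$, and $Y$ has canonical Gorenstein singularities.
\end{corollary}
\begin{proof}
Let $v\neq0$ be nonnegative on $\Sigma$. If $\val_vx=0$, then $\val_v\geq0$ on $\U^\circ$, which contradicts Proposition \ref{pcone}. So $\val_vx>0$. It follows that $W_F\subseteq\VV(x)$ for every proper face $F$. Conversely, $\VV(x_j)=W_F$ for $F=\Sigma\cap e_j^\perp$, $j\in\ninv$. This proves the first claim.

By \eqref{KY}, the form $x\Om$ generates the canonical sheaf of $Y$. Let $E$ be a divisor on a resolution of $Y$. By (L1), either $\ord_E\Om\geq0$, or $\ord_E\Om=-1$ and $\ord_E$ is monomial, in which case $\ord_Ex\geq1$. So $x\Om$ is regular on the resolution, and $Y$ is canonical. Canonical singularities are rational, hence Cohen--Macaulay \cite{El}, so $Y$ is Gorenstein.
\end{proof}

\subsection{Smoothness in codimension two}\label{4.3}
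Let $\Xi$ be the matrix with columns $\xi_1,\ldots,\xi_c$, chosen integral. The matrices
\[
\begin{bmatrix}\La&\Xi\\-\Xi^\top&0\end{bmatrix},\qquad\begin{bmatrix}\B\\0\end{bmatrix}
\]
form a compatible pair, and the first one is invertible over $\Qset$. Passing to this pair, with the new frozen variables inverted, replaces $Y^\circ$ by $Y^\circ\times(\Cset^\times)^c$. So in studying the singularities of $Y^\circ$ we may assume that $\La$ is invertible. Then $\Pi^{N/2}$ is a multiple of $\Om^{-1}$, and $\om$ is a symplectic form on $(Y^\circ)^\reg$.

\begin{proposition}\label{pcodim}
The singular locus of $Y^\circ$ has no component of codimension two.
\end{proposition}
\begin{proof}
Assume that $\La$ is invertible, and let $Z$ be such a component. The open subset of $Y^\circ$ where all $x_i$ with $i\neq k$ are nonzero is defined by the $k$-th exchange relation alone \cite[Lemma 4.1]{BFZ}, and it is smooth. So two distinct mutable variables $x_i,x_j$ vanish on $Z$.

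Since $Y^\circ$ is canonical and Gorenstein, near a general point of $Z$ it is analytically the product of a Du Val singularity and a smooth germ \cite{Re}. Thus it is the quotient of a ball in $\Cset^2\times\Cset^{N-2}$ by a finite subgroup of $\mathrm{SL}_2(\Cset)$. The form $\om$ pulls back to an invariant symplectic form on the ball. The fixed locus $Z_0$, which lies over $Z$, is then a symplectic submanifold. Let $a,b$ be the pullbacks of $x_i,x_j$. They vanish on $Z_0$. The quotient map is \'etale in codimension one, so their divisors are reduced and have no common component.

Let $\wt P$ be the normalization of a component of $\{b=0\}$ that contains $Z_0$. Choose a divisor $\wt Z\subset\wt P$ over $Z_0$ and a general point of it. At this point $\wt P$ and $\wt Z$ are smooth, and $\wt Z\to Z_0$ is \'etale. So near it the pullback of $\om$ to $\wt P$ has rank $N-2$, and its kernel is a line field transverse to $\wt Z$. At general points of $\wt P$ this line field is spanned by $H_b$, and
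\[
H_b(a)=\la_{ji}\,ab=0\quad\mbox{on }\wt P.
\]
Hence $a$ is constant on the integral curves of the line field. Those that meet $\wt Z$ fill an open subset of $\wt P$, and $a$ vanishes on $\wt Z$. So $a$ vanishes on $\wt P$, a contradiction.
\end{proof}

\subsection{Proof of Theorem B}
(i) By Corollary \ref{ccan}, $W_\Sigma^\circ=Y^\circ$. By Theorem A(i) and normality, $\wt W_\Sigma\cong Y^\circ$. So the level sets are the fibers of an equivariant morphism $Y^\circ\to C_\Sigma$. The subtorus $T_0\subseteq T(\B)$ generated by $\xi_1,\ldots,\xi_c$ maps isogenously onto $C_\Sigma$. Hence the action map $T_0\times Y_{\Sigma,1}\to Y^\circ$ is finite, \'etale and surjective. It follows that every smooth stratum of $Y^\circ$ is the $T_0$-orbit of a smooth stratum of $Y_{\Sigma,1}$, which is a leaf by Theorem A. The smooth strata of $Y^\circ$ are stable under the connected group $T(\B)$, so they are the $T(\B)$-orbits of leaves.

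(ii) The claim about $Y$ is in Corollary \ref{ccan}. For the rest, assume that $\La$ is invertible, as in Sect. \ref{4.3}. Then $Y^\circ$ is a single level set, so its smooth strata have even dimension. By normality and Proposition \ref{pcodim}, its singular locus has codimension at least $4$. A variety with rational Gorenstein singularities and a symplectic form on its smooth locus has symplectic singularities \cite[Theorem 6]{Na1}. Such a variety is terminal if and only if its singular locus has codimension at least $4$ \cite[Corollary 1]{Na2}.\qed

\section{Root of unity quantum side: representations over the strata}
In this section we prove Theorem C.

\subsection{Restriction to a face}\label{5.1}
Let $\TT_\ep$ be the initial quantum torus, with basis $X^m$, $m\in\Zset^N$, and product $X^mX^{m'}=\ep^{\La(m,m')/2}X^{m+m'}$. Identify $L$ with a central subalgebra by $x^m\mapsto X^{\ell m}$. The trace of left multiplication on the free $L$-module $\TT_\ep$ is
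\begin{equation}\label{trace}
\tr X^m=\ell^NX^m\ \mbox{ if }m\in\ell\Zset^N,\qquad\tr X^m=0\ \mbox{ otherwise.}
\end{equation}
We use the following results of \cite{HLY}, recalled in \cite[Theorem 3.1]{MNTY}. If $\ell$ is odd and coprime to the $d_k$, then $\U\subseteq\U_\ep$, and $\U_\ep$ is a Cayley--Hamilton algebra over $\U$. In particular it is integral over $\U$. If $\U_\ep$ is finitely generated, then so is $\U$, and $\U_\ep$ is a finite $\U$-module.

As $\U$ is normal, the characteristic polynomials of the elements of $\U_\ep$ have coefficients in $\U$. For $v\in\Sigma^\vee$, the monomial valuation $\val_v$ of $\TT_\ep$ is nonnegative on $\U$. By integrality it is nonnegative on $\U_\ep$. So all exponents of $\U_\ep$ lie in $\Sigma$, and deleting the monomials outside a face $F$ is an algebra homomorphism
\[
\rho_{\ep,F}:\U_\ep\to\TT_{\ep,F}.
\]

\begin{lemma}\label{lnil}
Let $\mm\in W_F$. Every irreducible representation of $\U_\ep/\mm\U_\ep$ is killed by $\Ker\rho_{\ep,F}$. If $\mm$ lies in the image of $O_F$, then it is a composition factor of the pullback of an irreducible representation of $\TT_{\ep,F}$.
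\end{lemma}
\begin{proof}
By \eqref{trace}, $\rho_F\circ\tr=\tr\circ\rho_{\ep,F}$. If $\rho_{\ep,F}(a)=0$, then $\tr a^n\in\Ker\rho_F\subseteq\mm$ for all $n\geq1$. By Newton's identities and the Cayley--Hamilton theorem, $a$ is nilpotent modulo $\mm\U_\ep$. So the kernel maps to a nil ideal of the finite dimensional algebra $\U_\ep/\mm\U_\ep$, and it kills the irreducible representations.

If $\mm$ is the image of $\mathfrak n\in O_F$, the same argument applies to the kernel of $\U_\ep\to\TT_{\ep,F}/\mathfrak n\TT_{\ep,F}$. So the representation is a quotient of the image of this map. It is therefore a subquotient of the left module $\TT_{\ep,F}/\mathfrak n\TT_{\ep,F}$.
\end{proof}

\subsection{Proof of Theorem C}
(i) The monomials with exponents in $K_F+\ell M_F$ are central in $\TT_{\ep,F}$, and this lattice has index $\ell^{2r_F}$ in $M_F$. So $\TT_{\ep,F}$ and its subalgebras have PI degree at most $\ell^{r_F}$. Now apply Lemma \ref{lnil}.

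(ii) Let $\A_q$ be the quantum cluster algebra over $\Cset[q^{\pm1/2}]$ \cite{BZ}. It specializes onto $\A=\U$ at $q^{1/2}=1$, and onto $\A_\ep$ at $q^{1/2}=\ep^{1/2}$ \cite[Theorem 5.7]{NTY}. The integrality argument of Sect. \ref{5.1} applies to infinitely many $\ep$, so the exponents of $\A_q$ lie in $\Sigma$. Thus restriction to the face $F$ is also a homomorphism $\rho_{q,F}$ on $\A_q$.

Let $e=\dim F$. By Theorem A(ii), $\rho_F(\U)$ contains $e$ algebraically independent elements. Lift them to $\rho_{q,F}(\A_q)$. The ordered monomials of degree at most $n$ in the lifts are linearly independent over $\Cset(q^{1/2})$. Their span therefore has $\binom{n+e}{e}$ distinct lexicographic leading exponents, all of size $O(n)$. So there are finitely many elements of $\rho_{q,F}(\A_q)$ whose leading exponents generate a sublattice $M'\subseteq M_F$ of finite index.

The case $\ell=1$ is trivial. By excluding finitely many prime divisors of $\ell>1$, we can ensure that the leading coefficients of these elements do not vanish at $\ep^{1/2}$, and that $\ell$ is coprime to the nonzero invariant factors of $\La|_{M'}$. Then the quantum torus of $M'$ has PI degree $\ell^{r_F}$. A multilinear identity of $\rho_{\ep,F}(\U_\ep)$ passes to its algebra of leading terms, and then, by central localization, to this quantum torus. So the domain $\rho_{\ep,F}(\U_\ep)$ has PI degree $\ell^{r_F}$. It is a finite module over $\Cset[W_F]$. Hence all its irreducible representations over a dense open subset of $W_F$ have dimension $\ell^{r_F}$ \cite[Sect. 2.1]{MNTY}. Shrink this subset so that it lies in the image of $O_F$. By Lemma \ref{lnil} and a comparison of dimensions, these representations are pulled back from $\TT_{\ep,F}$.

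(iii) By \cite[Theorem 5.2]{MNTY}, $\U_\ep$ is a Poisson order over $\U$ with the GSV bracket. So the isomorphism class of $\U_\ep/\mm\U_\ep$ is constant on leaves \cite{BG}. It is also constant on $T(\B)$-orbits \cite[Sect. 3.3]{MNTY}. The finiteness statements now follow from Theorem B(i) and Corollary \ref{cmain}(iii). The fully Azumaya locus is the set of $\mm$ over which all irreducible representations have the maximal dimension. It is open and dense, and it meets $Y^\circ$ in a union of smooth strata. So it contains $(Y^\circ)^\reg$, and Theorem B(ii) gives the bound on the codimension.\qed

\section{A special case and an example}
\subsection{All frozen variables inverted}
When $\ninv=\varnothing$, Proposition \ref{pcone} gives $\Sigma=\Rset^N$, so there is only one face.

\begin{corollary}
Let $\U$ be a finitely generated upper cluster algebra with a GSV bracket and with all frozen variables inverted. The symplectic leaves of $Y$ are the smooth strata of the common level sets of the monomials $x^m$, $m\in\Ker\La$. If $\La$ is invertible over $\Qset$, then $Y$ has terminal symplectic singularities and finitely many leaves.
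\end{corollary}

\subsection{The Kronecker quiver with one frozen variable}
Adding a frozen variable to the Kronecker example of \cite[Sect. 7.4]{MNTY} already gives infinitely many torus orbits of leaves, and a nontrivial cover $\wt W_F\to W_F^\circ$. Take $\ex=\{1,2\}$, $\ninv=\{3\}$ and
\[
\B=\begin{bmatrix}0&-2\\2&0\\-1&1\end{bmatrix},\qquad\La=\begin{bmatrix}0&-1&0\\1&0&0\\0&0&0\end{bmatrix}.
\]
The exchange relations are $x_1x_1'=x_2^2+x_3$ and $x_2x_2'=x_1^2+x_3$. Put $z=(x_1^2+x_2^2+x_3)/(x_1x_2)$. Then
\[
x_1'=x_2z-x_1,\qquad x_2'=x_1z-x_2,\qquad x_3z=x_1'x_2'-x_1x_2.
\]
The seed is acyclic, so $\U^\circ=\Cset[x_1,x_2,z][x_3^{-1}]$ by \cite{BFZ}. The polynomial $x_3=x_1x_2z-x_1^2-x_2^2$ is irreducible, and its valuation is $\val_{e_3}$. Hence $\U=\Cset[x_1,x_2,z]$. The torus $T(\B)=\Cset^\times$ acts on $x_1,x_2,z$ with weights $1,1,0$. The cone of exponents is
\[
\Sigma=\{m\in\Rset^3\mid m_3\geq0,\ m_1+m_2+2m_3\geq0\}.
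\]
It has four faces.
\begin{itemize}
\item For $F=\Sigma$ we have $K_F=\Zset e_3$. The leaves are the smooth surfaces $x_3=h$, $h\in\Cset^\times$.
\item For the facet $m_3=0$ we have $K_F=0$, and $W_F^\circ=\{x_3=0,\ x_1x_2\neq0\}$ is one leaf.
\item For the line $F=\Rset(1,-1,0)$, the variety $W_F=W_F^\circ$ is the line $x_1=x_2=0$. With $u=x_1/x_2$ we have $\rho_F(z)=u+u^{-1}$. So $\wt W_F\cong C_F=\Cset^\times$ is a double cover of the line. Each point of the line is a leaf fixed by $T(\B)$.
\item The other facet gives the same line, so it is not essential.
\end{itemize}
Here \eqref{crit} fails for the one-dimensional face. The cover $u\mapsto u+u^{-1}$ is the quotient of a maximal torus of $\mathrm{SL}_2$ by the Weyl group.

\end{document}
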